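\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{corollary*}{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bG}{\mathbf{G}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title{The Congruence Subgroup Property for Lattices of Large Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Serre's congruence subgroup conjecture holds, over every number field, for every group of $S$-rank at least $11$, provided in type $A_{n-1}$ that the rank is also at least $(n+3)/2$. It holds for all lattices in $\SL_n$, $n\ge 10$, over a local field of characteristic zero, including those coming from division algebras. The proof is dynamical.
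\end{abstract}

\maketitle

\section*{Introduction}

Stuck and Zimmer \cite{SZ}, building on the normal subgroup theorem of Margulis \cite{Mar}, showed that the stabilizers of an ergodic probability-preserving action of a lattice in a higher-rank simple Lie group are finite or of finite index. This dichotomy has since been carried to lattices in products and their commensurators \cite{CP}, to stationary actions \cite{BH}, \cite{Cre}, \cite{BBHP}, and to lattices without property (T) \cite{MY}.

These results do not say what the subgroups of finite index are. The expected answer is Serre's conjecture \cite{Ser}: up to a finite error, they are the congruence subgroups.

Let $\bG$ be an absolutely almost simple, simply connected group over a number field $k$. Let $S$ be a finite set of places which contains the archimedean ones and contains no finite place where $\bG$ is anisotropic. Put $r=\sum_{v\in S}\operatorname{rank}_{k_v}\bG$ and assume $r\geq 2$. Completing $\bG(k)$ with respect to the finite-index subgroups of $\bG(\cO_S)$ gives an exact sequence
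\[
1\to C^S(\bG)\to \widehat G\to \bG(\bA^S)\to 1,
\]
where $\bA^S$ is the ring of adeles away from $S$. The \textbf{congruence kernel} $C^S(\bG)$ is trivial exactly when every finite-index subgroup is a congruence subgroup. The conjecture asserts that it is finite.

This is known for $k$-isotropic groups, and for anisotropic groups not of type $A$, $D_4$ or $E_6$ \cite{PR10}. The main obstacle has been the groups built from division algebras. For the norm one group of a division algebra, the accounts \cite{PR10}, \cite{Rap} record no case in which the conjecture is known. Theorem \ref{T:main} states:

\begin{theorem*}
Suppose that $r\ge 11$ and, if $\bG$ has type $A_{n-1}$, that $2r\ge n+3$. Then $C^S(\bG)$ is finite and central.

In type $A_{n-1}$ the bound $11$ can be replaced by $10$, and by $9$ when $n$ is even.
\end{theorem*}

So for each $\bG$ the conjecture holds as soon as $|S|$ is large. Nothing is assumed about $k$ or about the $k$-subgroups of $\bG$. A single place can suffice (Corollaries \ref{C:division} and \ref{C:SLn}):

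\begin{corollary*}
Let $\Delta$ be a central division algebra of degree $n\ge10$ over a number field. If $\Delta$ splits at some place of $S$, then $\SL_1(\Delta)$ has finite congruence kernel.

Every lattice in $\SL_n(\mathbb R)$, $\SL_n(\mathbb C)$ or $\SL_n(\mathbb Q_p)$, $n\ge 10$, has the congruence subgroup property.
\end{corollary*}

We do not prove the whole conjecture. The method does not reach small rank, nor $\mathrm{SU}(p,q)$ at a single place.

The last step of the proof uses the Margulis--Platonov description of the normal subgroups of $\bG(k)$. For $\SL_1(\Delta)$ this is a theorem of long standing (see \cite[\S3.5]{PR10}). For the outer forms of type $A$, the triality forms and $E_6$ we take it from the recent preprint \cite{OAI}.

\subsection*{Quotients of Congruence Subgroups}

Let $\Gamma$ be a congruence subgroup of covolume $V$. We show that if $\Gamma$ surjects onto a power $F^D$ of a fixed nontrivial finite group then $D\ll V^{2/(r-1)+\varepsilon}$ (Theorem \ref{T:powers}). For abelian $F$ the exponent improves to $1/(2r-1)+\varepsilon$ (Theorem \ref{T:abelian}).

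On the other hand, a non-congruence quotient can be conjugated by the commensurator $\bG(k)$. If the congruence kernel is infinite, this produces quotients $F^D$ with $D$ at least a fixed power of $V$. For large $r$ the two estimates are incompatible.

\subsection*{Surgery on Flats}

The upper bounds are quantitative forms of the normal subgroup theorem. By the pigeonhole principle, some element of $\Gamma$ of length $O(\log V)$ dies in a positive proportion of the $D$ factors. In the corresponding cover there is then a place where an orbit of the split torus can be rerouted with only a bounded change at its far end.

Such places have density about $V^{-2}$. A wall of a flat of side $\ell$ has volume $\ell^{r-1}$, so it meets many of them once $\ell$ exceeds $V^{2/(r-1)}$. Rerouting shows that the distribution of the far end is almost invariant under a simple factor. This forces the degree of the cover to be at most roughly $e^{\ell}$. It is essential that the flats are much larger than the diameter of the congruence quotient.

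\subsection*{Related Work}

The survey of Prasad and Rapinchuk \cite{PR10} describes the known cases, due to Bass--Milnor--Serre, Matsumoto, Raghunathan, Kneser, Rapinchuk, Tomanov and others. Those proofs use unipotent elements or large semisimple subgroups. The closest results that apply to all types are those of Prasad--Rapinchuk \cite{PR16} and Rapinchuk \cite{Rap}. They treat infinite sets $S$ of positive density.

The idea that a non-central congruence kernel forces many finite quotients is due to Platonov--Rapinchuk \cite{PlR93} and Lubotzky \cite{Lub}. Section \ref{S:comm} is a quantitative version of it. Sublinear bounds for the number of generators in higher rank were proved by Fr\k{a}czyk--Mellick--Wilkens \cite{FMW}, and Slutsky \cite{Slu} saves a power of $\log V$ in congruence towers. The application here needs a saving of most of $V$.

The division of the argument into almost invariance and a spectral gap is that of Margulis. The commutator step for products follows ideas of Margulis \cite{Mar} and Shalom \cite{Sha}; see also \cite{BS}. Obtaining invariance one root group at a time is familiar from Einsiedler--Katok \cite{EK}.

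\section{Lattices and Mixing}

\subsection{Notation}

Until Section \ref{S:final}, $\bG$ is $k$-anisotropic. Let $G=G_1\times\cdots\times G_s$ be the product of the noncompact groups among $\bG(k_v)$, $v\in S$. We use the following standard facts \cite{PlR94}, \cite{Mar}.
\begin{itemize}
\item If $\bG$ is $k_v$-isotropic, then $\bG(k_v)$ is generated by unipotent elements and its proper normal subgroups are central.
\item Every finite-index subgroup of $\bG(\cO_S)$ is a cocompact lattice in $G$ and projects densely to each proper subproduct.
\end{itemize}

Fix a torsion-free subgroup $\Lambda$ of finite index in $\bG(\cO_S)$. It need not be a congruence subgroup.

\begin{definition}
A \textbf{level subgroup} is a group $\Gamma=\Lambda\cap U$ with $U$ an open subgroup of $\bG(\bA^S)$.
\end{definition}

Write $X=\Gamma\backslash G$, $V=\vol X$ and $\mu=\vol/V$. Constants, including $c,C>0$, may depend on $\Lambda$ and on other fixed data, but never on $\Gamma$.

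Embed each $G_i$ in a special linear group. Let $\|g\|$ be the largest operator norm of the components of $g^{\pm1}$. Let $B_\eta$ be the set of $g$ for which all components of $g^{\pm1}$ are within $\eta$ of $1$. As $\Lambda$ is cocompact, there is $\eta_0$ such that $h\mapsto xh$ is injective on $B_{\eta_0}$ for all $\Gamma$ and all $x\in X$.

For a function $f$ on a quotient of $G$ put $\pi(g)f(x)=f(xg)$ and
\[
\|f\|_{\Lip}=\|f\|_\infty+\sup_{0<\eta\le1}\ \sup_{h\in B_\eta}\eta^{-1}\|\pi(h)f-f\|_\infty .
\]
Then $\|\pi(g)f\|_\Lip\ll\|g\|^2\|f\|_\Lip$. We fix symmetric smooth probability densities $\sigma_\eta$ supported in $B_\eta$. They are products over the factors, and each of their Sobolev norms is bounded by a power of $1/\eta$.

\subsection{Spectral Gap}

A family of unitary representations has a \textbf{$G_i$-gap} if its direct sum has no almost invariant vectors for $G_i$. By Clozel's theorem \cite{Clo}, the representations $L^2_0(\Gamma'\backslash G)$, with $\Gamma'$ a congruence subgroup of $\bG(\cO_S)$, have a $G_i$-gap for every $i$.

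\begin{lemma}\label{L:gap}
Let $\Gamma$ range over the level subgroups, and $M$ over the normal subgroups of $\Gamma$ with finite abelian quotient. The representations $L^2_0(M\backslash G)$ have a $G_i$-gap for every $i$.
\end{lemma}
\begin{proof}
If $s=1$ this is property (T), so let $s\ge2$. The group $\Gamma$ has index at most $b=[\bG(\cO_S):\Lambda]$ in a congruence subgroup $\Gamma'$. Hence $L^2(M\backslash G)$ is a sum of spaces of sections of flat unitary bundles of rank at most $b$ over $\Gamma'\backslash G$. Consider one of these.

Fix a symmetric probability measure $\kappa$ on $G_i$, uniform on a compact generating neighborhood of $1$. Applying Clozel's theorem to the level sets of a function $h$ on $\Gamma'\backslash G$ gives
\[
\Big\|h-\int h\Big\|_1\ll\int\|\pi(g)h-h\|_1\,d\kappa(g).
\]
Let $\mathcal H$ be the spectral subspace of $\pi(\kappa)$ for $[1-\eta,1]$, and suppose it contains orthonormal sections $f_0,\dots,f_b$. By this inequality the function $x\mapsto\langle f_j(x),f_{j'}(x)\rangle$ is within $O(\sqrt\eta)$ of $\delta_{jj'}$ in $L^1$. For $\eta$ small in terms of $b$, the Gram matrix is then invertible at some point. This is impossible in rank $b$.

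So $\mathcal H$ is finite-dimensional. The factors other than $G_i$ preserve it, and so act trivially on it. As $M$ projects densely to $G_i$, the space $\mathcal H$ consists of constants.
\end{proof}

A $G_i$-gap implies uniform exponential decay of the matrix coefficients of smooth vectors (\cite{CHH}, \cite[Chapter 5]{GN}, \cite[\S3]{KS}). Thus on $L^2_0(X)$ we have $\|\pi(\sigma_\eta)\pi(g)\pi(\sigma_\eta)\|\ll\eta^{-C}\|g\|^{-c}$.

\begin{lemma}\label{L:mix}
For a Lipschitz function $f$ on $X\times X$ and $g\in G$,
\[
\int f(x,xg)\,d\mu(x)=\iint f\,d\mu\,d\mu+O\big(V^2\|f\|_\Lip\|g\|^{-c}\big).
\]
\end{lemma}
\begin{proof}
Partition $X$ into $O(V\eta^{-C})$ sets $E\subset x_EB_\eta$. Then $f$ is uniformly within $O(\eta\|f\|_\Lip)$ of $\sum f(x_E,x_{E'})\,\pi(\sigma_\eta)1_E\otimes\pi(\sigma_\eta)1_{E'}$. Apply the operator bound to each term, with $\eta$ a small negative power of $\|g\|$.
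\end{proof}

\section{Surgery on Flats}

\subsection{The Big Cell}\label{SS:cell}

Choose a subproduct $G'$ of $G$. It will be either $G$ or the product of all factors but one. Fix a maximal split torus of $G'$ and a system of simple roots. Let $N^\pm$ be the corresponding unipotent groups, and let $Z$ be the centralizer of the torus in $G$. Note that $Z$ contains the omitted factor if there is one. For $\alpha$ simple, $N_{\pm\alpha}$ is the group with Lie algebra $\mathfrak g_{\pm\alpha}+\mathfrak g_{\pm2\alpha}$.

For each simple $\alpha$ choose $a_\alpha$ in the torus so that $g\mapsto a_\alpha^{-1}ga_\alpha$ expands $\mathfrak g_\alpha$ and is trivial on the other simple root spaces. For an integer vector $t=(t_\alpha)$ put $a^t=\prod a_\alpha^{t_\alpha}$. Then $\log\|a^t\|\asymp|t|$ for large $|t|$. When all $t_\alpha$ are large, $a^tN^+a^{-t}$ and $a^{-t}N^-a^t$ are exponential contractions of $N^+$ and $N^-$. Write $\one=(1,\dots,1)$.

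An element of the open \textbf{big cell} $N^+ZN^-$ is written $g=g^+g^0g^-$. These coordinates are rational functions whose denominators depend only on $g^0$. Suppose $g^0$ is bounded and $\|g\|\le V^C$. Then the coordinates are defined on a polynomially small neighborhood of $g$, with size and Lipschitz constant polynomial in $V$.

The next lemma is a form of Anosov shadowing. We write $g\approx h$ when $g^{-1}h\to1$ uniformly.

\begin{lemma}\label{L:shadow}
Fix $p$. Let $v_1,\dots,v_p$ range over a compact subset of the big cell, and let all coordinates of $t_1,\dots,t_{p-1}$ tend to infinity. Put
\[
s_j=t_1+\dots+t_{j-1},\qquad g_j=v_1a^{t_1}\cdots v_{j-1}a^{t_{j-1}},\qquad g=g_pv_p.
\]
Then $g$ eventually lies in the big cell, and for $1\le j\le p$,
\[
g^0a^{-s_p}\approx v_1^0\cdots v_p^0,\qquad g^-\approx v_p^-,\qquad g_j^{-1}g^+a^{s_j}\approx v_j^+(v_1^0\cdots v_{j-1}^0)^{-1}.
\]
\end{lemma}
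\begin{proof}
Use induction on $p$. For $j\ge2$ write $g=ha^{t_{j-1}}h'$ with $h'=v_ja^{t_j}\cdots v_p$. By induction $h=h^+za^{s_{j-1}}h^-$ and $h'=h'^+z'a^{s_p-s_j}h'^-$, where $h^\pm,h'^\pm,z,z'$ are bounded and have the stated approximate values.

Put $b=za^{s_j}$. Then $g_j=h^+bq$ with $q\approx1$. So $y=qh'^+$ lies in the big cell, with $y^+\approx v_j^+$ and $y^0,y^-\approx1$. Now
\[
g=h^+(by^+b^{-1})\cdot b\,y^0y^-z'a^{s_p-s_j}h'^- .
\]
Moving $y^-$ to the right keeps it small, and this gives $g^0$ and $g^-$. Also $g^+=h^+by^+b^{-1}\approx v_1^+$ and $g_j^{-1}g^+a^{s_j}=q^{-1}y^+z^{-1}$.
\end{proof}

For $m,y\in G$ with $g=y^{-1}my$ in the big cell, define
\begin{equation}\label{E:theta}
\theta_m(y)=yg^+=my\,(g^-)^{-1}(g^0)^{-1}.
\end{equation}
The orbit of $\theta_m(y)$ has the past of $y$ and the future of $my$.

\begin{lemma}\label{L:theta}
We have $\theta_m(ya^t)=\theta_m(y)a^t$ and $\theta_{\gamma m\gamma^{-1}}(\gamma y)=\gamma\theta_m(y)$. The inverse of $\theta_m$ is $\theta_{m^{-1}}$. The Jacobian of $\theta_m$ at $y$ for Haar measure is the modulus of $\Ad(g^0)$ on $\mathfrak n^+$.
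\end{lemma}
\begin{proof}
The point $\theta_m(y)$ is the unique element of $yN^+\cap myZN^-$, which gives the first three claims. The map preserves the coset $yN^+$, and acts on it by $yn\mapsto y(gn)^+$. Up to a translation, its derivative at $n=1$ is the action of $\Ad(g^0g^-)$ on $\mathfrak g/(\mathfrak z+\mathfrak n^-)$. The action of $g^-$ there is unipotent.
\end{proof}

\subsection{Almost Symmetries}\label{SS:sym}

In the rest of this section $(\Gamma,M)$ runs through a sequence of pairs. Here $\Gamma$ is a level subgroup, $M$ is a normal subgroup of finite index in $\Gamma$, and $V\to\infty$. Limits are taken along this sequence.

Let $\ell$ be the integer part of a fixed positive power of $V$, and let $\delta=1/\log V$. Put $t_*=K\ell\one$, where $K$ is a large integer constant. Define an operator on bounded functions on $M\backslash G$ by
\[
Tf(x)=\int f(xha^{t_*})\,\sigma_\delta(h)\,dh .
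\]

\begin{definition}
The group of \textbf{almost symmetries} is
\[
\cL=\Big\{u\in G:\ \sup_{\|f\|_\Lip\le1}\|T(\pi(u)f-f)\|_\infty\to0\Big\}.
\]
\end{definition}

The suprema are equicontinuous in $u$. So $\cL$ is a closed subgroup, and the convergence is uniform on its compact subsets. It contains $N^+$, since for $u\in N^+$ the element $a^{t_*}ua^{-t_*}$ is within $O(e^{-c\ell})$ of $1$.

\begin{definition}
A sequence of functions $w$ on $X$ is \textbf{spread}, with mean $\lambda$, if
\[
\sup_{x\in X}\int|w(xh)-\lambda|\,\sigma_\delta(h)\,dh\to0 .
\]
\end{definition}

\begin{lemma}\label{L:spread}
Suppose that $w(x)=W(xa^{t_*})$, where $\|W\|_\Lip\le e^{C_0\ell}$ and $\int|W-\lambda|\,d\mu\to0$. If $K$ is large in terms of $C_0$, then $w$ is spread with mean $\lambda$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{L:mix} to the tensor product of the density of $xh$ with $|W-\lambda|$.
\end{proof}

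\begin{proposition}\label{P:surgery}
Let $u\in G$. Suppose that for each $\varepsilon>0$, and each late term of the sequence, there are finitely many functions $w_j\ge0$ on $X$ and $\Gamma$-equivariant maps $\theta_j\colon\{x\in G:w_j(\Gamma x)>0\}\to G$ with the following properties.
\begin{enumerate}
\item $\theta_j(x)\in xB_{e^{-\ell}}$ and $\theta_j(x)a^{t_*}\in Mxa^{t_*}uB_\varepsilon$.
\item $\theta_j$ carries $w_j\vol$ to a measure $w_j'\vol$.
\item The averages over $j$ of $w_j$ and of $w_j'$ are spread with mean $1$.
\end{enumerate}
Then $u\in\cL$.
\end{proposition}
\begin{proof}
Let $\|f\|_\Lip\le1$ and $x\in G$, and put $\sigma(y)=\sigma_\delta(x^{-1}y)$. By (3) and (2), up to $o(1)$,
\[
Tf(x)=\operatorname*{avg}_j\int w'_j(y)\,\sigma(y)f(ya^{t_*})\,dy=\operatorname*{avg}_j\int w_j(y)\,\sigma(\theta_j(y))f(\theta_j(y)a^{t_*})\,dy .
\]
Replacing $\sigma(\theta_j(y))$ by $\sigma(y)$ costs $O(V\delta^{-C}e^{-\ell})$. Replacing $f(\theta_j(y)a^{t_*})$ by $f(ya^{t_*}u)$ costs $O(\varepsilon)$. By (3), what remains is $T\pi(u)f(x)+o(1)$.
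\end{proof}

\subsection{Bounding the Index}

\begin{proposition}\label{P:withgap}
Let $G'=G$. Suppose the representations $L^2_0(M\backslash G)$ have a $G_i$-gap, and that $\cL$ meets $(N_{-\alpha}\setminus\{1\})Z$ for each simple root $\alpha$ of $G_i$. Then $\log[\Gamma:M]\ll\ell$.
\end{proposition}
\begin{proof}
If $uz\in\cL$ with $1\ne u\in N_{-\alpha}$, then $\cL$ contains $N_\alpha$ and $uN_\alpha u^{-1}$. By the Bruhat decomposition in rank one, the latter group is conjugate under $N_\alpha$ to $N_{-\alpha}$. So $\cL$ contains $N_{\pm\alpha}$ for each simple root of $G_i$, and hence $\cL\supset G_i$.

Fix $x$ and let $\nu$ be the probability measure $f\mapsto Tf(x)$ on $M\backslash G$. Write $\sigma_1=\sigma\otimes\sigma'$, with $\sigma$ on $G_i$. Let $\rho$ be any compactly supported probability density on $G_i$, and let $e$ be a smooth one. The operator $\pi(e)\pi(\sigma')$ sends bounded functions to Lipschitz functions. Hence $\nu*\rho*e*\sigma'-\nu*e*\sigma'\to0$ in total variation.

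Take $\rho=\sigma$ and $\rho=\sigma*\delta_g$, and let $e$ run through an approximate identity. It follows that the density $h$ of $\nu*\sigma_1$ satisfies $\|\pi(g)h-h\|_1\to0$ for each $g\in G_i$. By the gap, $\sqrt h$ tends to a constant in $L^2$. So the support of $h$ eventually has at least half the volume of $M\backslash G$. That support lies in $xB_1a^{t_*}B_1$, which has volume at most $e^{C\ell}$.
\end{proof}

When all factors have rank one, the next statement takes the place of property (T).

\begin{proposition}\label{P:nogap}
Let $s\ge2$. Let $\cL_i$ be the group of almost symmetries for $G'=\prod_{j\ne i}G_j$, defined with the same $K$, $\ell$ and $a_\alpha$ for all $i$. Suppose each $\cL_i$ contains an element with noncentral $G_i$-component. Then $\log[\Gamma:M]\ll\ell\log\ell$.
\end{proposition}
\begin{proof}
Let $\Omega_i$ be a compact symmetric generating neighborhood of $1$ in $G_i$. For a bounded function $f$ on $M\backslash G$ put $|f|_i=\sup_{g\in\Omega_i}\|\pi(g)f-f\|_\infty$. Let $S_j$ be the $G_j$-factor of $\pi(\sigma_1)$, and let $T_j$ be the $G_j$-factor of $\pi(\sigma_\delta)\pi(a^{t_*})$.

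\emph{Contraction in one factor.} Fix $i$. The operator $T'=\prod_{j\ne i}T_j$ commutes with $G_i$. It differs from $T$ by $O(\delta)$ on the Lipschitz unit ball. So $G_i$ normalizes $\cL_i$. Taking commutators of $G_i$ with the given element shows that $\cL_i\supset G_i$.

Let $|f|_i\le1$ and $\psi=\pi(\sigma_1)f$. For $g$ in a compact subset of $G_i$, the functions $b(g)=(\pi(g)-1)\psi$ have bounded Lipschitz norm. Moreover
\[
(\pi(gh)-\pi(hg))\psi=(\pi(g)-1)b(h)-(\pi(h)-1)b(g).
\]
So commutators of elements of a compact subset of $G_i$ move $T'\psi$ by $o(1)$, uniformly in $f$. Since $G_i$ is perfect, Baire's theorem shows that each element of $\Omega_i$ is a product of boundedly many such commutators. Hence eventually $R_i=T'\pi(\sigma_1)$ satisfies $|R_if|_i\le\frac12|f|_i$ for all $f$.

\emph{Contraction in all factors.} An averaging operator supported in $\Omega_j^L$ moves $f$ by at most $L|f|_j$. It multiplies $|f|_j$ by at most $2L+1$, and it does not increase $|f|_i$ for $i\ne j$. Let $J=\lceil2\log_2\ell\rceil$ and $R=\prod_jS_j^J(T_jS_j)^J$. For every $i$,
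\[
R=\Big(\prod_{j\ne i}S_j^J\Big)R_i^J\,(T_iS_i)^J,\qquad\text{so}\qquad|Rf|_i\ll2^{-J}J\ell\,|f|_i.
\]
Thus eventually $|Rf|_i\le\frac12|f|_i$ for all $i$. Also $\|Rf-f\|_\infty\ll J\ell\sum_i|f|_i$.

Take for $f$ the distance from a base point in the word metric given by $\prod\Omega_i$. The oscillation of $R^pf$ tends to $0$ as $p\to\infty$, while $\|R^pf-f\|_\infty\ll J\ell$. So $M\backslash G$ has diameter $O(J\ell)$, and its volume is at most $e^{CJ\ell}$.
\end{proof}

\section{Powers of a Finite Group}

\begin{theorem}\label{T:powers}
Let $F$ be a nontrivial finite group and $\varepsilon>0$. If a level subgroup of covolume $V$ surjects onto $F^D$, then $D\ll V^{2/(r-1)+\varepsilon}$.
\end{theorem}

We first find a short element that dies in many factors. We then reroute orbits across it.

\subsection{A Short Relation}

Fix $G'$ as in Section \ref{SS:cell}, and fix a constant $\eta$ much smaller than $\eta_0$.

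\begin{lemma}\label{L:relation}
Let $V$ be large and let $\Phi$ be a finite set of homomorphisms $\Gamma\to F$. There are $1\ne m\in\Gamma$ and a set $\Xi\subset B_\eta^2$ with the following properties.
\begin{enumerate}
\item $\|m\|\le V^C$, and $m$ is killed by at least $|\Phi|/(|F|+1)^2$ members of $\Phi$.
\item $\vol\Xi\gg1/V$.
\item For $y\in\Xi$, the element $g=y^{-1}my$ lies in the big cell, and $g^+$ and $g^0$ are bounded.
\end{enumerate}
\end{lemma}
\begin{proof}
Cover $X$ by $O(V)$ sets of the form $xB_\eta$. Choose a multiple $t$ of $\one$ for which $n\mapsto a^{-t}na^t$ expands the Haar measure of $N^+$ by a factor comparable to $C_1V$, where $C_1$ is a large constant. There are then $\gg C_1V$ elements $n_j\in N^+\cap B_\eta$ such that the points $b_j=n_ja^t$ satisfy $b_i\notin b_jB_\eta^2$ for $i\neq j$.

Some $|F|+1$ of the points $\Gamma b_j$ lie in one covering set. So $\gamma_jb_j\in xB_\eta$ for these $j$, with $\gamma_j\in\Gamma$ and a fixed $x\in G$. Each member of $\Phi$ takes the same value on two of the $\gamma_j$. For the most frequent pair put $m=\gamma_j^{-1}\gamma_i$. Then $mb_i\in b_jB_\eta^2$. So $m\ne1$ and (1) holds.

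Put $\Xi=n_i(B_\eta\cap a^tB_\eta a^{-t})$, which has volume $\gg1/V$. For $y\in\Xi$ we have $y^{-1}my\in B_\eta^3a^tB_\eta^3a^{-t}$. So (3) follows from Lemma \ref{L:shadow}.
\end{proof}

Since $\Lambda$ is torsion-free, $m$ is noncentral in every factor. We need it to be visible in each simple root direction. Let $Y_\alpha(y)$ be the $\mathfrak g_{-\alpha}$-component of $\log(y^{-1}my)^-$.

\begin{lemma}\label{L:visible}
For each simple root $\alpha$, we have $\|Y_\alpha(y)\|\ge V^{-C}$ on at least half of $\Xi$.
\end{lemma}
\begin{proof}
Work in the factor $\bG(k_v)$ to which $\alpha$ belongs. Take an absolutely irreducible representation $\rho$ over $k_v$ whose highest weight line $k_ve$ has as stabilizer the standard maximal parabolic not containing $N_{-\alpha}$. Let $\lambda$ be the restricted weight of $e$, and let $\operatorname{pr}$ be the projection to the weight space of $\lambda-\alpha$. For an endomorphism $A$ put
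\[
P_A(y)=\operatorname{pr}\big(\rho(y)^{-1}A\rho(y)e\big).
\]

\emph{Claim: $P_A$ vanishes identically only if $A$ is scalar.} Suppose $P_A=0$, and fix $y$. Let $\mathcal W$ be the $ZN^+$-module generated by $e$ and $\rho(y)^{-1}A\rho(y)e$. Replacing $y$ by $yh$ with $h\in ZN^+$ shows that $\operatorname{pr}\mathcal W=0$.

If $\mathcal W\ne k_ve$, then Engel's theorem gives a weight vector $\xi\in\mathcal W\setminus k_ve$ with $\mathfrak n^+\xi\subset k_ve$. The simple root spaces generate $\mathfrak n^+$, and only multiples of $e$ are killed by $\mathfrak n^+$. So $\xi$ has weight $\lambda-\beta$ for a simple root $\beta$. Since $\mathfrak g_{-\beta}e=0$ for $\beta\ne\alpha$, we have $\beta=\alpha$, a contradiction. Thus every $\rho(y)e$ is an eigenvector of $A$. The eigenvalue is constant since $\bG$ is connected, and the claim follows.

So the norm of $P_A$, in a fixed finite-dimensional space of regular functions, is comparable to the distance of $A$ from the scalars. Take $A=\rho(m)^{-1}$. The product formula, applied to a nonzero entry of $\Ad m-1$, gives $\|\Ad m-1\|_v\ge V^{-C}$. Hence $A$ is at distance at least $V^{-C}$ from the scalars, and $\|P_A\|\ge V^{-C}$.

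Products of unipotent one-parameter groups give a polynomial chart near $1$. The usual sublevel estimate for polynomials shows that $\|P_A(y)\|\le\tau\|P_A\|$ holds only on a subset of $B_\eta^2$ of volume $O(\tau^c)$. Take $\tau$ to be a large negative power of $V$. Finally, $P_A(y)$ is a bounded multiple of $d\rho(Y_\alpha(y))e$ for $y\in\Xi$.
\end{proof}

\subsection{Rerouting Across the Relation}

\begin{proof}[Proof of Theorem \ref{T:powers}]
There are finitely many $\Gamma$ of bounded covolume, and each is finitely generated. So if the theorem fails, there is a sequence with $V\to\infty$ and $D/(\ell\log\ell)\to\infty$, where $\ell=\lfloor V^{2/(r-1)+\varepsilon/2}\rfloor$. Let $\Phi$ be the set of the $D$ coordinate homomorphisms.

\emph{The case when some $G_i$ has rank at least two.} Take $G'=G$ and apply Lemma \ref{L:relation}. Let $M$ be the common kernel of the members of $\Phi$ that kill $m$. Then $\log[\Gamma:M]\gg D$. By property (T) and density of projections, the representations $L^2_0(M\backslash G)$ have a $G_i$-gap.

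Let $\alpha$ be a simple root of $G_i$. Take $y$ in the half of $\Xi$ given by Lemma \ref{L:visible}, and put $g=y^{-1}my$. Let $g_\alpha$ be the image of $g^-$ under the projection $N^-\to N_{-\alpha}$. For some integer $j=O(\log V)$, the element $a_\alpha^{-j}g_\alpha a_\alpha^j$ lies in a fixed compact subset of $N_{-\alpha}\setminus\{1\}$.

By the pigeonhole principle there is $\Xi_0\subset\Xi$, of volume at least $V^{-1}(\log V)^{-C}$, on which $j$ is constant and
\[
u(y)=(a_\alpha^{-j}g_\alpha a_\alpha^j)^{-1}(g^0)^{-1}
\]
varies by at most $\delta$. Along a subsequence, $u(y)\approx u$ for a fixed $u\in(N_{-\alpha}\setminus\{1\})Z$.

Let $w_0$ be the uniform probability density on $\Xi_0$, convolved on the right with $\sigma_{V^{-C}}$. Here $C$ is so large that $u(y)\approx u$ and the bounds on $g^+,g^0$ persist on its support. Let $w_0'$ be the density of its image under $\theta_m$. Define functions on $X$ by
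\[
w(x)=V\sum_{\gamma\in\Gamma}w_0(\gamma x),\qquad w'(x)=V\sum_{\gamma\in\Gamma}w_0'(\gamma x).
\]
By Lemma \ref{L:theta} and the bounds of Section \ref{SS:cell}, both have mean $1$, supremum at most $V^2(\log V)^C$, and Lipschitz norm at most $V^C$. The $\Gamma$-translates of the support of $w_0$ are disjoint. So $\theta(\gamma y)=\gamma\theta_m(y)$ defines an equivariant map carrying $w\vol$ to $w'\vol$.

Let $\mathcal T$ be the set of times $t=t_*-\tau$, where $\tau_\alpha=j$ and $\ell\le\tau_\beta<2\ell$ for $\beta\ne\alpha$. It has $\ell^{r-1}$ elements. Put
\[
w_t(x)=w(xa^t),\qquad w_t'(x)=w'(xa^t),\qquad\theta_t(x)=\theta(xa^t)a^{-t}.
\]
We check the conditions of Proposition \ref{P:surgery}. Condition (2) is clear. If $xa^t=\gamma y$, then \eqref{E:theta} gives
\[
\theta_t(x)=x\,a^tg^+a^{-t},\qquad\theta_t(x)a^{t_*}=(\gamma m\gamma^{-1})\,xa^{t_*}(a^{-\tau}g^-a^\tau)^{-1}(g^0)^{-1}.
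\]
The root components of $\log(a^{-\tau}g^-a^\tau)$ that involve a simple root other than $\alpha$ have size at most $V^Ce^{-c\ell}$. Since $\gamma m\gamma^{-1}\in M$, condition (1) holds when $K$ is large.

Let $L=C\log V$ with $C$ large. By Lemma \ref{L:mix}, $\int w_tw_{t'}\,d\mu=1+O(1/V)$ when $|t-t'|\ge L$. So the variance of the average of the $w_t$ is
\[
\ll V^{-1}+V^2(\log V)^C(L/\ell)^{r-1}\to0 .
\]
The same holds for the $w'_t$. Lemma \ref{L:spread} now gives condition (3), so $u\in\cL$.

Do this for each simple root of $G_i$. Proposition \ref{P:withgap} gives $D\ll\ell$, a contradiction.

\emph{The case when all $G_i$ have rank one.} Here $s=r$. For $i=1,\dots,r$ in turn, apply Lemma \ref{L:relation} with $G'=\prod_{j\ne i}G_j$, and discard the members of $\Phi$ that do not kill the resulting element. Let $M$ be the common kernel of those that remain. Again $\log[\Gamma:M]\gg D$.

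Fix $i$, with its $m$ and $\Xi$. The $G_i$-component $m_i$ of $m$ is bounded and noncentral. Its conjugacy class is unbounded, since the elements with bounded conjugacy class form a proper normal subgroup. Conjugate by one element of a compact generating set at a time. This gives $h\in G_i$ for which $h^{-1}m_ih$ lies in a fixed compact set containing no central element.

Replace $\Xi$ by $h\Xi$. This changes only the $G_i$-component of $g=y^{-1}my$, which is part of $g^0$. So $\|g\|\le V^C$, the element $g^0$ is still bounded, and its $G_i$-component stays away from the center.

Repeat the argument above with $u(y)=(g^0)^{-1}$, letting all $r-1$ coordinates of $\tau$ range over $[\ell,2\ell)$. It produces an element of $\cL_i$ with noncentral $G_i$-component. Proposition \ref{P:nogap} gives $D\ll\ell\log\ell$, a contradiction.
\end{proof}

\section{Abelian Quotients}

\begin{theorem}\label{T:abelian}
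Let $\varepsilon>0$. If $\Gamma$ is a level subgroup of covolume $V$ and $\Gamma/M$ is a finite abelian quotient, then $\log[\Gamma:M]\ll V^{1/(2r-1)+\varepsilon}$.
\end{theorem}

In an abelian cover, every commutator is a relation. An orbit with two interlaced near-returns can be rerouted by exchanging two of its segments. Near-returns are plentiful by the birthday principle. Throughout this section $G'=G$, and we use the notation of Section \ref{SS:sym} with $\ell=\lfloor V^{1/(2r-1)+\varepsilon}\rfloor$.

\subsection{Exchanging Segments}

Let $\mathbf t=(t_1,t_2,t_3,t_4)$ be four times, with all coordinates of each $t_{j+1}-t_j$ tending to infinity. For $x\in G$ put $x_j=xa^{t_j}$. Say that $x$ is \textbf{$\mathbf t$-matched}, with \textbf{mismatch} $(v,v')\in B_{\eta_0}\times B_{\eta_0}$, if
\[
x_3=\gamma x_1v,\qquad x_4=\gamma'x_2v'\qquad\text{for some }\gamma,\gamma'\in\Gamma .
\]
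These data are unique. Put
\[
m=\gamma^{-1}\gamma'\gamma\gamma'^{-1},\qquad\theta_{\mathbf t}(x)=\theta_m(x),\qquad\mathbf t^*=(t_1,\ t_1+t_4-t_3,\ t_1+t_4-t_2,\ t_4).
\]
The map $\theta_{\mathbf t}$ is $\Gamma$-equivariant, and $\mathbf t^{**}=\mathbf t$.

\begin{lemma}\label{L:swap}
There are a compact neighborhood $O$ of $(1,1)$ and continuous maps $\Theta\colon O\to G\times G$ and $z\colon O\to Z$ with the following property. If $x$ is $\mathbf t$-matched with mismatch $(v,v')\in O$, then $x'=\theta_{\mathbf t}(x)$ is defined, and:
\begin{enumerate}
\item $x'a^{t_1}\approx x_1v^+$ and $x'a^{t_4}\approx mx_4(v'^-)^{-1}z(v,v')^{-1}$;
\item $x'$ is $\mathbf t^*$-matched with mismatch $\approx\Theta(v,v')$, and $\theta_{\mathbf t^*}(x')=x$.
\end{enumerate}
Moreover $(x^{-1}mx)^0\approx z(v,v')$, $\Theta(1,1)=(1,1)$, and $z(1,u)=1$ for $u\in N^-$.
\end{lemma}
\begin{proof}
Put $(v_1,v_2,v_3,v_4)=(v,v'^{-1},v^{-1},v')$. The matching equations give
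\[
mx_4=x_1\,v_1a^{t_4-t_3}\,v_2a^{t_3-t_2}\,v_3a^{t_2-t_1}\,v_4 .
\]
Apply Lemma \ref{L:shadow} to this product. It gives (1) and the value of $(x^{-1}mx)^0$, with $z=v_1^0v_2^0v_3^0v_4^0$.

Put $c_j=v_j^+(v_1^0\cdots v_{j-1}^0)^{-1}$. The same lemma shows that the orbit of $x'$ at the four times $\mathbf t^*$ is approximately at
\[
x_1c_1,\qquad\gamma^{-1}x_4c_2,\qquad\gamma^{-1}\gamma'x_3c_3,\qquad\gamma^{-1}\gamma'\gamma x_2c_4 .
\]
So $x'$ is $\mathbf t^*$-matched, with $\Theta(v,v')=(c_1^{-1}vc_3,\ c_2^{-1}v'^{-1}c_4)$ and with lattice elements $m\gamma'$ and $m\gamma$. The associated commutator is
\[
(m\gamma')^{-1}(m\gamma)(m\gamma')(m\gamma)^{-1}=m^{-1}.
\]
Hence $\theta_{\mathbf t^*}(x')=\theta_{m^{-1}}\theta_m(x)=x$.
\end{proof}

\subsection{Counting Near-Returns}

Fix a simple root $\alpha$ and a large integer constant $H$. Let $\mathcal T$ be the set of $\mathbf t$ with
\[
t_j=t_*-h_j\ell\one-\tau_j,\qquad(h_1,h_2,h_3,h_4)=(H^3+H^2+H,\ H^2+H,\ H,\ 0).
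\]
Here $\tau_j\in\{0,\dots,\ell-1\}^r$, subject to $(\tau_4)_\alpha=0$. For $\phi\in C_c(O)$ define a function $w^\phi_{\mathbf t}$ on $X$. It equals $V^2\phi(v,v')$ at $\mathbf t$-matched points with mismatch $(v,v')\in O$, and $0$ elsewhere. Here $C_c(O)$ means continuous functions supported in the interior of $O$.

\begin{lemma}\label{L:returns}
Let $H$ be large, and $K$ large in terms of $H$. Then the averages over $\mathbf t\in\mathcal T$ of $w^\phi_{\mathbf t}$ and of $w^\phi_{\mathbf t^*}$ are spread with mean $\int\phi$.
\end{lemma}
\begin{proof}
By linearity, positivity and uniform approximation, we may take $\phi=\phi_1\otimes\phi_2$ with each $\phi_j$ Lipschitz. Define $\kappa_j$ on $X\times X$ by $\kappa_j(y,yv)=V\phi_j(v)$, and $0$ elsewhere. Both of its marginals are constant and equal to $\int\phi_j$. We have $w^\phi_{\mathbf t}(x)=\kappa_1(x_1,x_3)\kappa_2(x_2,x_4)$.

Let $f$ be a function on $X^4$ with $\|f\|_\Lip\le e^{C\ell}$, where $C$ does not depend on $H$. Then
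\begin{equation}\label{E:four}
\int f(x_1,x_2,x_3,x_4)\,d\mu(x)=\int f\,d\mu^4+O(e^{-\ell}).
\end{equation}
Indeed, the three gaps in $\mathbf t$ have sizes about $H^3\ell$, $H^2\ell$ and $H\ell$. As a function of $(x_1,x_2)$ the integrand has Lipschitz norm at most $e^{CH^2\ell}$. So Lemma \ref{L:mix} separates $x_1$ from the other points. Then separate $x_2$, and then $x_3$. For $\mathbf t^*$ the gaps come in the opposite order, and we start with the last point.

By \eqref{E:four} the first moment tends to $\int\phi$. For two quadruples with differences $d_j=t_j'-t_j=O(\ell)$, it also gives
\[
\int w^\phi_{\mathbf t}w^\phi_{\mathbf t'}\,d\mu=Q_1(d_1,d_3)\,Q_2(d_2,d_4)+O(e^{-\ell}),
\]
where
\[
Q_j(d,d')=\iint\kappa_j(y,y')\,\kappa_j(ya^d,y'a^{d'})\,d\mu(y)\,d\mu(y').
\]
Always $|Q_j|\ll V$. Let $L=C\log V$ with $C$ large. If $|d|\ge L$ or $|d'|\ge L$, then Lemma \ref{L:mix} in that variable gives $Q_j=(\int\phi_j)^2+O(1/V)$.

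For $\mathcal T$, and also for its image under $*$, the proportions of pairs of quadruples are:
\begin{itemize}
\item $O((L/\ell)^{2r})$ with $|d_1|,|d_3|<L$;
\item $O((L/\ell)^{2r-1})$ with $|d_2|,|d_4|<L$;
\item $O((L/\ell)^{4r-1})$ with all four $|d_j|<L$.
\end{itemize}
Since $V(L/\ell)^{2r-1}\to0$, the variance tends to $0$. Lemma \ref{L:spread} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:abelian}]
Each $\Gamma$ has finite abelianization \cite{Mar}. So it suffices to show $\log[\Gamma:M]\ll\ell$ along any sequence with $V\to\infty$.

Choose compact neighborhoods $O_0\subset O_1\subset O$ of $(1,1)$ such that $\Theta(O_0)$ lies in the interior of $O_1$ and $\Theta(O_1)$ in the interior of $O$. Let $\alpha$ be a simple root. Choose $1\ne u\in N_{-\alpha}$ with $(1,u)$ in the interior of $O_0$. Let $\phi\in C_c(O_0)$ be a probability density supported very near $(1,u)$. We apply Proposition \ref{P:surgery} to $w_{\mathbf t}=w_{\mathbf t}^\phi$ and $\theta_{\mathbf t}$, for $\mathbf t\in\mathcal T$.

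The commutator $m$ lies in $M$. By \eqref{E:theta}, the displacement at time $t_1$ lies in $N^+$. It is bounded, so the displacement at time $0$ is at most $e^{-\ell}$ for $K$ large. The displacement at time $t_4$ lies in $ZN^-$, and by Lemma \ref{L:swap} it is as close to $u^{-1}$ as we like. The vector $\tau_4=t_*-t_4$ is nonnegative with zero $\alpha$-coordinate. So conjugation by $a^{\tau_4}$ fixes $u$ and does not expand $ZN^-$. This gives condition (1) for $u^{-1}$.

The inverse of $\theta_{\mathbf t}$ is $\theta_{\mathbf t^*}$. So the image density $w'_{\mathbf t}$ is $w_{\mathbf t}\circ\theta_{\mathbf t^*}$ times the Jacobian of $\theta_{\mathbf t^*}$. Let $\chi\in C_c(O_1)$ be nonnegative and equal to $1$ near $\Theta(O_0)$. Let $\phi'$ be the product of $\chi$, $\phi\circ\Theta$ and the modulus of $\Ad z$ on $\mathfrak n^+$. Lemmas \ref{L:theta} and \ref{L:swap} give
\[
|w'_{\mathbf t}-w^{\phi'}_{\mathbf t^*}|\le o(1)\,w^{\chi}_{\mathbf t^*}.
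\]
By Lemma \ref{L:returns}, the averages of $w_{\mathbf t}$ and of $w'_{\mathbf t}$ are spread. The first has mean $1$. So does the second, since they have the same integral over $X$.

Thus $u^{-1}\in\cL$. This holds for every $\alpha$, so Lemma \ref{L:gap} and Proposition \ref{P:withgap} complete the proof.
\end{proof}

\section{Conjugating by the Commensurator}\label{S:comm}

In this section $\bG$ has type $A_{n-1}$, $D_4$ or $E_6$. Let $d$ be its dimension and $l$ its absolute rank. Let $d_0$ be the largest dimension of the flag variety of a minuscule coweight:
\[
\begin{array}{c|ccc}
 & d & l & d_0\\\hline
A_{n-1} & n^2-1 & n-1 & \lfloor n^2/4\rfloor\\
D_4 & 28 & 4 & 6\\
E_6 & 78 & 6 & 16
\end{array}
\]

\begin{definition}
An \textbf{$S$-extension} is a locally compact group $E$ with a continuous open surjection $p\colon E\to\bG(\bA^S)$ having profinite kernel $\mathcal C$, together with a dense homomorphic lift of $\bG(k)$.
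\end{definition}

The group $\widehat G$ is an $S$-extension. Fix an $S$-extension and a subgroup $\mathcal C_1$ that is open in $\mathcal C$ and normal in $E$. Let $N$ be an open normal subgroup of $\mathcal C_1$ such that $F=\mathcal C_1/N$ is simple, possibly abelian. Let $\cN$ be the set of $E$-conjugates of $N$.

\begin{theorem}\label{T:finiteorbit}
If $(r-1)d_0>2d$ and $(2r-1)l>d$, then $\cN$ is finite.
\end{theorem}

\subsection{Local Groups}

Put $\bar E=E/\mathcal C_1$ and $\bar{\mathcal C}=\mathcal C/\mathcal C_1$, and let $e=|\bar{\mathcal C}|$. The group $\bar E$ acts transitively on $\cN$.

Choose a compact open subgroup $U=\prod U_q\subset\prod\bG(\cO_q)$ meeting $\bG(k)$ in a torsion-free group. Choose an open normal subgroup $\widehat U$ of $p^{-1}(U)$ with $\widehat U\cap\mathcal C\subset N$. After shrinking $U$ we may assume $p(\widehat U)=U$. The map $\mathcal C_1\to F$ extends to a homomorphism $\varphi\colon\mathcal C_1\widehat U\to F$ that is trivial on $\widehat U$. Put $\Lambda=\bG(k)\cap\mathcal C_1\widehat U$.

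The image $\widetilde U=\prod\widetilde U_q$ of $\widehat U$ in $\bar E$ maps isomorphically onto $U$. It commutes with $\bar{\mathcal C}$ and fixes $N$.

Let $q\notin S$ be a place where $\bG$ is isotropic, and put $G_q=\bG(k_q)$. Let $Z_q$ be the centralizer of $\bar{\mathcal C}$ in the preimage of $G_q$ in $\bar E$. It has finite index there, so it is a finite central extension of $G_q$. Put $H_q=[Z_q,Z_q]$. Then:
\begin{itemize}
\item $H_q$ is a perfect central extension of $G_q$, normal in $\bar E$. It is open in $Z_q$, since the Lie algebra is perfect.
\item No proper subgroup of $H_q$ maps onto $G_q$. In particular $H_q$ has no proper subgroup of finite index.
\item An element of $\bar E$ with trivial $q$-component acts trivially on $Z_q$ modulo its center, and so centralizes $H_q$.
\end{itemize}

Let $\Sigma$ be the set of $q$ for which $H_q$ acts nontrivially on $\cN$. For $q\in\Sigma$, normality shows that $H_q$ does not fix $N$. So the stabilizer of $N$ in $H_q$ maps onto a proper subgroup $I_q$ of $G_q$.

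If $\Sigma$ is empty, then the stabilizer of $N$ is open and contains every $H_q$. It therefore has finite index, since only finitely many places are anisotropic. So it suffices to show that $\Sigma$ is empty.

\begin{lemma}\label{L:domain}
Let $U'$ be an open subgroup of $U_q$, and let $U''$ be the closed subgroup generated by its $e$-th powers. Let $\Gamma$ be the level subgroup of elements of $\Lambda$ with $q$-component in $U''$. Let $\mathcal G$ be a set of $g\in H_q$ with $p(g)^{-1}U'p(g)\subset U_q$.

Then $\Gamma$ surjects onto $F^D$. For nonabelian $F$, the exponent $D$ is the number of distinct conjugates of $N$ by $\mathcal G$. For abelian $F$, it is the dimension of the span of the conjugates of $\varphi|_{\mathcal C_1}$ by $\mathcal G$.
\end{lemma}
\begin{proof}
Let $g\in\mathcal G$. It centralizes $\prod_{q'\ne q}\widetilde U_{q'}$. If $x\in\widetilde U_q$ lies over $U'$, then $g^{-1}xg\in\bar{\mathcal C}\times\widetilde U$, so $g^{-1}x^eg\in\widetilde U$. Lift $g$ to $E$. Then $x\mapsto\varphi(g^{-1}xg)$ is defined on the compact open group of elements of $\mathcal C_1\widehat U$ with $q$-component in $U''$.

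That group contains $\mathcal C_1$, and $\Gamma$ is dense in it. Finally, $\mathcal C_1$ surjects onto $F^D$ under any $D$ of these homomorphisms that have distinct kernels on $\mathcal C_1$ (nonabelian case) or independent restrictions to $\mathcal C_1$ (abelian case).
\end{proof}

\subsection{Large Split Places}

\begin{lemma}\label{L:large}
Under the hypotheses of Theorem \ref{T:finiteorbit}, $\Sigma$ contains only finitely many places at which $\bG$ splits.
\end{lemma}
\begin{proof}
Let $q\in\Sigma$ be such a place, with residue field of large order $Q$ prime to $e|F|$. Then $U_q=\bG(\cO_q)$ is hyperspecial and perfect, so $\widetilde U_q\subset H_q$. As $U_q$ is a maximal subgroup of $G_q$, we have $I_q=U_q$.

Let $U^\sharp$ be the conjugate of $U_q$ by the value at a uniformizer of a minuscule coweight realizing $d_0$. Let $U'$ be the first congruence subgroup of $U^\sharp$. Then
\[
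U'\subset U_q,\qquad[U_q:U']\le Q^d,\qquad[U^\sharp:U^\sharp\cap U_q]\ge Q^{d_0}.
\]
Apply Lemma \ref{L:domain}, taking for $\mathcal G$ the preimage of $U^\sharp$ in $H_q$. Here $U''=U'$, so $V\ll Q^d$.

If $F$ is nonabelian then $D\ge Q^{d_0}$. Theorem \ref{T:powers} gives $Q^{d_0}\ll Q^{2d/(r-1)+\varepsilon}$, which bounds $Q$.

Suppose $F$ is abelian. The lift $\widetilde U'$ of $U'$ is a normal Sylow subgroup of the preimage of $U'$, so it is normal in $\mathcal G$. It fixes $\varphi|_{\mathcal C_1}$. Hence the span of the conjugates is a representation of $\mathcal G/\widetilde U'$, a finite central extension of $\bG(\mathbb F_Q)$.

The commutator subgroup of this extension is perfect. It acts nontrivially because $U^\sharp\not\subset I_q$, so it has a nontrivial composition factor. By Landazuri--Seitz \cite{LS}, a nontrivial irreducible projective representation of a Chevalley group of rank $l$ over $\mathbb F_Q$, in characteristic prime to $Q$, has dimension $\gg Q^l$. So $D\gg Q^l$. Theorem \ref{T:abelian} gives $Q^l\ll Q^{d/(2r-1)+\varepsilon}$, which again bounds $Q$.
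\end{proof}

\subsection{Enlarging the Set of Places}

\begin{lemma}\label{L:fixed}
There is $r_0$, depending only on $\bG$ and $q$, such that $q\notin\Sigma$ whenever $r\ge r_0$.
\end{lemma}
\begin{proof}
Let $q\in\Sigma$ have residue characteristic $p_0$. Choose a unipotent $u\in G_q\setminus I_q$. The Jacobson--Morozov theorem gives $a\in G_q$ with $aua^{-1}=u^{p_0^2}$, where $\Ad a$ is diagonalizable with eigenvalues $p_0^i$, $|i|\le d$. Lift $a$ to $H_q$. For a large $j_0$ there is $y\in\widetilde U_q\cap H_q$ lying over $u^{p_0^{2j_0}}$. It topologically generates a pro-$p_0$ group.

For $j>j_0$, apply Lemma \ref{L:domain} to $\mathcal G=\{y^ia^j:i\in\mathbb Z\}$. We may take for $U'$ a principal congruence subgroup of level $p_0^{dj+O(1)}$. Then $[U':U'']$ is bounded. So $V\ll p_0^{Cj}$ with $C=d^2[k_q:\mathbb Q_{p_0}]$.

The element $y^{p_0^{2(j-j_0)}}$ lies over $a^jua^{-j}$, so it does not fix $a^jNa^{-j}$. For nonabelian $F$ this gives $D\gg p_0^{2j}$.

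For abelian $F$ it shows that $y$ acts on the span with order $p_0^i\gg p_0^{2j}$. If $|F|=p_0$, then $y$ is unipotent, so $D>p_0^{i-1}$. Otherwise $y$ has an eigenvalue of order $p_0^i$, whose degree over the prime field is $\gg p_0^i$. So again $D\gg p_0^{2j}$.

Letting $j\to\infty$ contradicts Theorem \ref{T:powers} once $r-1>C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:finiteorbit}]
Suppose $q\in\Sigma$, so that $\cN$ is infinite. By Lemma \ref{L:large} and Chebotarev's theorem, there are infinitely many split places outside $S\cup\Sigma$. Choose a finite set $S_1$ of them such that $\bG$ has $(S\cup S_1)$-rank at least $r_0$. We construct an $(S\cup S_1)$-extension that violates Lemma \ref{L:fixed}.

Divide $E$ by the intersection of the members of $\cN$. Then $\mathcal C_1$ is $F^{\cN}$ if $F$ is nonabelian, and is elementary abelian otherwise.

Let $v\in S_1$, and let $E_v$ be the preimage of $H_v$ in $E$. It normalizes each member of $\cN$. It acts on each corresponding quotient by inner automorphisms, since $H_v$ has no nontrivial finite quotient. Hence the centralizer of $\mathcal C_1$ in $E_v$ maps onto $H_v$. Let $L_v$ be the closure of the commutator subgroup of this centralizer.

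The group $L_v$ is normal in $E$. It is a topologically perfect central extension of $H_v$, and hence of $G_v$, with profinite kernel $L_v\cap\mathcal C$. The dual of this kernel embeds in $H^2_{\rm ct}(G_v,\mathbb R/\mathbb Z)$. That group is finite by Moore \cite{Moo}. So $L_v\cap\mathcal C$ is finite.

Therefore $E'=E/\prod_{v\in S_1}L_v$ is an $(S\cup S_1)$-extension. The image of $\mathcal C_1$ in it is $\mathcal C_1'=\mathcal C_1/A$, where $A$ is finite and normal in $E$. The local group at $q$ for $(E',\mathcal C_1')$ is the image of $H_q$.

If $F$ is nonabelian, then $A$ is trivial, because $E$ permutes the infinitely many factors of $F^\cN$ transitively. So $H_q$ still moves $N$.

Suppose $F$ is abelian. If $H_q$ fixed the kernel of every character of $\mathcal C'_1$, then, being perfect, it would fix every such character. It also acts trivially on the finite group $A$. So it would act unipotently, and hence trivially, on the characters of $\mathcal C_1$. This contradicts $q\in\Sigma$.

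In both cases $H_q$ moves an open normal subgroup of $\mathcal C_1'$ with quotient $F$. This contradicts Lemma \ref{L:fixed} for $S\cup S_1$.
\end{proof}

\section{The Congruence Kernel}\label{S:final}

Let $G_{\mathcal A}$ be the product of the compact groups $\bG(k_q)$ over the finite places where $\bG$ is anisotropic. We use two results.

\smallskip
\noindent\emph{Margulis--Platonov} (\cite[\S3.5]{PR10} for inner forms of type $A$, \cite{OAI} in general). Every noncentral normal subgroup of $\bG(k)$ is the preimage of an open normal subgroup of $G_{\mathcal A}$.

\smallskip
\noindent\emph{The metaplectic kernel} (\cite[Theorems 2 and 3]{PR10}). Given the preceding statement, a central congruence kernel is isomorphic to a quotient of the group of roots of unity in $k$. It is trivial if $S$ contains a finite place, or a real place $v$ with $\bG(k_v)$ not topologically simply connected.

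\subsection{Groups of Large Rank}

\begin{theorem}\label{T:main}
Suppose that one of the following holds:
\begin{itemize}
\item $\bG$ is not of type $A$, and $r\ge11$;
\item $\bG$ has type $A_{n-1}$, $2r\ge n+3$, and $r\ge10$;
\item $\bG$ has type $A_{n-1}$ with $n$ even, $2r\ge n+3$, and $r\ge9$.
\end{itemize}
Then $C^S(\bG)$ is central in $\widehat G$ and finite.
\end{theorem}
\begin{proof}
By the known cases \cite{PR10}, we may assume that $\bG$ is anisotropic of type $A_{n-1}$, $D_4$ or $E_6$. The table shows that the hypotheses of Theorem \ref{T:finiteorbit} hold. Take $E=\widehat G$ and $\mathcal C=C^S(\bG)$.

\emph{Every open normal subgroup $N_0$ of $\mathcal C$ contains an open subgroup that is normal in $E$.} Among the open subgroups $\mathcal C_1$ of $\mathcal C$ normal in $E$, choose one minimizing $[\mathcal C_1:\mathcal C_1\cap N_0]$. If this index exceeds $1$, choose a maximal normal subgroup $N$ of $\mathcal C_1$ containing $\mathcal C_1\cap N_0$. By Theorem \ref{T:finiteorbit} the intersection of the conjugates of $N$ is open. It gives a smaller index, a contradiction.

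So it suffices to show that each finite group $\bar{\mathcal C}=\mathcal C/\mathcal C_1$ is central in $\bar E=E/\mathcal C_1$. Let $H$ be the closed subgroup generated by all the $H_q$. It centralizes $\bar{\mathcal C}$. The quotient $\bar E/H$ is a finite extension of $G_{\mathcal A}$, and $\bG(k)$ is dense in it.

By Margulis--Platonov, every continuous finite quotient of $\bar E/H$ factors through $G_{\mathcal A}$. Hence $\bar{\mathcal C}\subset H$. The preimage of $G_{\mathcal A}$ in $\bar E$ centralizes every $H_q$, and so it centralizes $\bar{\mathcal C}$. Together with $H$ it generates $\bar E$. Thus $\mathcal C$ is central, and therefore finite.
\end{proof}

\subsection{Division Algebras and Lattices in Special Linear Groups}

\begin{corollary}\label{C:division}
Let $\bG=\SL_1(\Delta)$, where $\Delta$ is a central division algebra of degree $n\ge10$ over $k$. Suppose $\Delta$ splits at some $v\in S$, as it always does when $n$ is odd or $k$ has a complex place.

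Then $C^S(\bG)$ is finite and central. If $v$ is not complex, every finite-index subgroup of $\bG(\cO_S)$ is a congruence subgroup.
\end{corollary}
\begin{proof}
We have $r\ge n-1$, so Theorem \ref{T:main} applies. The last statement follows from the description of the metaplectic kernel, since $\SL_n(\mathbb R)$ is not simply connected.
\end{proof}

\begin{corollary}\label{C:SLn}
Let $n\ge10$. Every irreducible lattice in a finite product of groups $\SL_n$ over local fields of characteristic zero has finite congruence kernel.
\end{corollary}
\begin{proof}
By Margulis' arithmeticity theorem \cite{Mar}, the lattice is commensurable with some $\bG(\cO_S)$, where $\bG$ has type $A_{n-1}$ and $r\ge n-1$. Apply Theorem \ref{T:main}.
\end{proof}

\end{document}
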